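\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\PP}{\mathbb{P}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Ci}{\mathcal{C}}
\newcommand{\hh}{\hat h}
\newcommand{\Gdiv}{\Gamma^{\mathrm{div}}}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\tr}{tr}

\newtheorem{thm}{Theorem}[section]
\newtheorem{propo}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{D}[thm]{Definition}
\numberwithin{equation}{section}

\title[Effective Mordell--Lang in arbitrary rank]{An effective Mordell--Lang theorem beyond the Manin--Dem'janenko rank condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be a subvariety of an abelian variety and let $\Gamma$ be a finitely generated group of algebraic points, of any rank. Suppose that $\Gamma$ reduces to zero modulo an ideal whose logarithmic norm is large, and not much smaller than the heights of the generators. We prove the Mordell--Lang statement for $X$ and $\Gamma$ with an effective height bound, linear in the height of $X$. For a transverse curve the bound also holds on the sum of $\Gamma$ and all subgroups of codimension two.

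Ramification supplies the required congruences. We obtain the effective Mordell Conjecture, in any rank, for large quadratic twists whose Mordell--Weil group has small generators. We also solve $x^4+y^4=p$ in rational numbers for every large prime $p=a^4+b^4$.
\end{abstract}
\maketitle

\section{Introduction}

Varieties are irreducible and defined over $\overline\Q$. We fix an abelian variety $A\subset\PP^n$ of dimension $g$, with origin $(1:0:\dots:0)$. The embedding is assumed to be projectively normal and given by a symmetric line bundle $L$. The N\'eron--Tate height is $\hh$, and $h_2(X)$ is the projective height of a variety $X$. A curve in $A$ is \emph{transverse} if it lies in no translate of a proper abelian subvariety. For $X\subset A$ we let $X^\circ$ be the set of points of $X$ which lie on no positive dimensional translate of an abelian subvariety contained in $X$. Thus $X^\circ=X$ for a curve of genus at least $2$. For a subgroup $\Gamma$ of $A$, the group of points having a non-zero multiple in $\Gamma$ is $\Gdiv$.

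The Mordell--Lang theorem says that $X^\circ\cap\Gamma$ is finite when $\Gamma$ is finitely generated \cite{Voj,Fal91,Fal94}. Its proof does not bound the heights of these points, and the same is true of the recent proof of the abelian Zilber--Pink Conjecture \cite{OAI}.

The classical way to obtain a height bound is the method of Manin and Dem'janenko \cite{Dem,Man}. For a transverse curve in a power $E^N$ of an elliptic curve, it bounds the height of the $k$-rational points when $E(k)$ has rank less than $N$. Checcoli, Veneziano and Viada made this explicit \cite{CVV,Via,VV}. The theorem of Garcia-Fritz and Pasten on curves with many automorphisms \cite{GP} also requires small rank. So do the $p$-adic methods \cite{Col,BD}, which moreover give no height bound. Without a rank condition there are the results of Alp\"oge \cite{Alp} for curves mapping to Hilbert modular stacks, and those of Harrison \cite{Har} for non-complete curves in semi-abelian varieties.

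The first case beyond the Manin--Dem'janenko condition is a curve in $E^2$ with $E(k)$ of rank $2$. More generally one wants an effective bound for the points of a transverse curve lying in $\Gamma+B$, where $B$ runs through the subgroups of codimension $2$. This is the problem of the optimal rank for weak-transverse curves, which is left open in \cite{Via}. A non-effective bound in $E^N$ is due to R\'emond and Viada \cite{RV}.

In this article we solve these problems for a class of groups of arbitrary rank. The condition on the rank is replaced by a congruence condition.

\begin{D}\label{depth}
Fix a finite set $\Sigma$ of primes outside which the closure of $A$ in $\PP^n$ is an abelian scheme. Let $\Gamma\subset A(K)$ be a group of positive rank, with $K$ a number field. Let $\mathfrak a$ be the ideal of $K$ of largest norm, prime to $\Sigma$, modulo which every point of $\Gamma$ reduces to zero. The \emph{depth} of $\Gamma$ is
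\[
\delta(\Gamma)=\frac{\log N\mathfrak a}{[K:\Q]}.
\]
We let $\lambda(\Gamma)$ be the least number such that the points of $\Gamma$ with $\hh\le\lambda(\Gamma)$ generate a subgroup of finite index.
\end{D}

The depth does not depend on $K$, and $\delta(\Gamma)\le\lambda(\Gamma)+O(1)$. Our main theorem applies when this inequality is not too far from an equality.

\begin{thm}\label{main}
For every $r\ge1$ there is an effectively computable $c=c(A,r)$ with the following property. Let $X\subset A$ be a subvariety and let $\Gamma\subset A(\overline\Q)$ be finitely generated of rank $r$ and of positive depth. Put
\[
\Lambda=2\deg X\cdot\max\Big(1,\frac{\lambda(\Gamma)}{\delta(\Gamma)}\Big),
\]
and assume that $\delta(\Gamma)\ge\Lambda^c$. Then
\[
\hh(x)\le\Lambda^c\big(\delta(\Gamma)+h_2(X)\big)
\]
in each of the following cases:
\begin{enumerate}
\item[(i)] $x\in X^\circ\cap\Gdiv$;
\item[(ii)] $X$ is a transverse curve and $x\in X\cap(\Gdiv+B)$, for an abelian subvariety $B$ of codimension at least $2$.
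\end{enumerate}
\end{thm}

The fields of definition of $X$ and $\Gamma$ play no role, and the hypothesis does not involve the height of $X$. For $X$ of bounded degree, it holds as soon as $\delta(\Gamma)$ is large and $\lambda(\Gamma)\le\delta(\Gamma)^{1+\varepsilon}$, with $\varepsilon=1/(2c)$.

The proof uses the method of Vojta and Faltings, with an induction on products of subvarieties as in R\'emond's work \cite{Rem00}. That method is ineffective because it needs a first point of large height on $X$ in order to exclude the others. We replace this first point by the tuple of generators of $\Gamma$, in the spirit of the anchor pairs of Bombieri's Thue--Siegel principle \cite{Bom}. When the tuple is a point of large height on a suitable fixed curve, the generalized Vojta inequality \cite{Rem05,Dil} already allows such a replacement. Here the generators need not satisfy any equation. We use only that they are close to the origin at the primes dividing $\mathfrak a$.

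The depth is a greatest common divisor in the sense of Silverman \cite{Sil}. The preprint \cite{GCD} applies the Vojta--Faltings method to bound such divisors on abelian surfaces; we use a large common divisor as an input. The key estimate is in Section~\ref{sec:int}. It shows that the auxiliary form of Section~\ref{sec:aux} can vanish at the origin to an order which is arbitrarily large compared with its cost in height.

\medskip

The congruence in Definition~\ref{depth} is automatic for twists. Let $A$ be defined over $\Q$ and let $d$ be a squarefree integer. We identify the rational points $A_d(\Q)$ of the quadratic twist with the points of $A(\Q(\sqrt d))$ on which conjugation acts as $-1$.

\begin{cor}\label{twist}
Given $A/\Q$ and $r$, there are effectively computable $\varepsilon>0$ and $c$ with the following property. Let $|d|\ge c$ and $\log|d|\le H\le(\log|d|)^{1+\varepsilon}$. Let $\Ci\subset A$ be a curve of genus at least $2$ and of degree at most $(\log|d|)^\varepsilon$. Assume one of the following:
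\begin{enumerate}
\item[(a)] $A_d(\Q)$ is generated, up to finite index, by at most $r$ points of height at most $H$;
\item[(b)] $A=E^N$, the curve $\Ci$ is transverse, $E_d(\Q)$ contains $\rho$ independent points of height at most $H$ with $1\le\rho\le r$, and
\[
\rank E_d(\Q)\le N-2+\rho.
\]
\end{enumerate}
Then every $x\in\Ci\cap A_d(\Q)$ satisfies
\[
\hh(x)\le\Big(\frac{2H\deg\Ci}{\log|d|}\Big)^{c}\big(\log|d|+h_2(\Ci)\big).
\]
\end{cor}

The same argument gives an effective inequality of the type conjectured by Vojta \cite{Voj87}, with a larger coefficient, over fields with small generators.

\begin{cor}\label{disc}
Let $\Ci$ be a smooth curve of genus at least $3$ over a number field $k$, embedded in its Jacobian $J$, and assume that $J$ is geometrically simple. Given $e$ and $r$, there are effectively computable $\varepsilon>0$ and $c$ with the following property. Let $x\in\Ci$, and suppose that $K=k(x)$ has degree at most $e$ over $k$ and discriminant $|D_K|\ge c$. Suppose that $J(K)/J(k)$ is generated, up to finite index, by at most $r$ points of height at most $H$, where $\log|D_K|\le H\le(\log|D_K|)^{1+\varepsilon}$. Then
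\[
\hh(x)\le\Big(\frac{2H}{\log|D_K|}\Big)^c\log|D_K|.
\]
\end{cor}

As an example we take the curves $x^4+y^4=p$, for which Dem'janenko's method works when $v^2=u^3-pu$ has rank at most $1$. For $p=17$ the rank is $2$. This case was a challenge of Serre, solved by Flynn and Wetherell \cite{FW}.

\begin{cor}\label{fermat}
There is an effectively computable $p_0$ such that, for every prime $p=a^4+b^4>p_0$ with $a,b\in\Z$, the only rational solutions of $x^4+y^4=p$ are $(\pm a,\pm b)$ and $(\pm b,\pm a)$.
\end{cor}

In this example the generators do come from a fixed curve, so it could also be approached through \cite{Rem05}.

Theorem~\ref{main} does not prove the effective Mordell Conjecture in general. For a given $\Gamma$ it covers only varieties of degree at most a small power of $\delta(\Gamma)$, and the generators of a typical twist are expected to be much larger than Corollary~\ref{twist} allows. Vojta's conjecture predicts such height bounds for a fixed curve with no hypothesis on the generators. The preprint \cite{GCD} mentions recently announced proofs of that conjecture; we have not examined them and we do not use them.

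\section{Preliminaries}

A \emph{constant} is a number at least $1$ which is effectively computable from $r$ and from $A$, given with its group law and a basis of $\End(A)$. The letter $c$ denotes a constant which may change from one occurrence to the next. We embed $A^r$ in $\PP^{n'}$ by the Segre map, so that its origin is again $(1:0:\dots:0)$.

\subsection{Heights of points and polynomials}
We work in a number field $K$ over which all the objects at hand are defined. Sums $\sum_v$ run over the places of $K$ with the weights $[K_v:\Q_v]/[K:\Q]$. For a vector $P$ we put $|P|_v=\max_i|P_i|_v$ and $h(P)=\sum_v\log|P|_v$. On $A$ and $A^r$ we have $|h-\hh|\le c$.

For a polynomial $F$, let $\|F\|_v$ be the maximum of the absolute values of the coefficients if $v$ is finite, and their sum if $v$ is infinite. We put $h(F)=\sum_v\log\|F\|_v$. For a power series $f=\sum f_i\tau^i$ and a radius $\rho>0$, we define $\|f\|_{v,\rho}$ in the same way from the numbers $|f_i|_v\rho^{|i|}$. These norms are submultiplicative.

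A \emph{family of size at most $S$} is a collection of real numbers $\gamma_v\ge1$, almost all equal to $1$, with $\sum_v\log\gamma_v\le S$.

\subsection{Heights of varieties}
Let $V\subset\PP^l$, with $l\le n'$. The height $h_2(V)\ge0$ is the one defined in \cite{Phi}. It differs from the height of the Chow form of $V$ by at most $c\deg V$. We use two standard results.

The first is the Arithmetic B\'ezout Theorem \cite{Phi}. If the form $Q$ does not vanish on $V$, then each component $V'$ of $V\cap\{Q=0\}$ satisfies
\begin{equation}\label{bez}
\begin{split}
\deg V'&\le\deg V\deg Q,\\
h_2(V')&\le h_2(V)\deg Q+\deg V\,\big(h(Q)+c\deg Q\big).
\end{split}
\end{equation}
The second is Zhang's inequality \cite[Theorem 5.2]{Zha}, which implies that
\begin{equation}\label{zhang}
V\text{ contains a point }y\text{ with }h(y)\le h_2(V)+1.
\end{equation}

\subsection{Siegel's Lemma and the Product Theorem}
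Consider a homogeneous linear system over $K$ in $\mathcal N$ unknowns, with at most $\mathcal N/2$ equations. If its coefficients are bounded by a family of size at most $S$, then it has a non-zero solution of height at most $S+\log\mathcal N+O_K(1)$. This is Siegel's Lemma \cite[Section 2.9]{BG}.

Let $\Phi\ne0$ be a form of bidegree $(d_1,d_2)$ on $\PP^u\times\PP^{u'}$, where $1\le u,u'\le n'$. Its \emph{index} at a point is the least value of $|i|/d_1+|i'|/d_2$ among the monomials $\tau^i\tau'^{\,i'}$ of its Taylor expansion there, in affine coordinates on the two factors. We use Faltings' Product Theorem in the following form, which follows from the explicit version in \cite{Eve}.

\begin{thm}[Faltings, Evertse]\label{product}
There is a constant $c$ with the following property. Let $0<\varepsilon\le1/2$ and $d_1/d_2\ge\varepsilon^{-c}$, and suppose that $\Phi$ has index greater than $\varepsilon$ at $P$. Then $P$ lies in a product $V_1\times V_2\ne\PP^u\times\PP^{u'}$ with
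\[
\deg V_i\le\varepsilon^{-c},\qquad d_i\,h_2(V_i)\le\varepsilon^{-c}\big(d_1+h(\Phi)\big)\qquad(i=1,2).
\]
\end{thm}

\subsection{Endomorphisms and generators}
Let $e_1,\dots,e_\varrho$ be the basis of $\End(A)$. For $\beta=\sum b_je_j\in\End(A)\otimes\Q$ we put $|\beta|=\max|b_j|$. Then $\hh(\beta x)\le c|\beta|^2\hh(x)$ on $A(\overline\Q)\otimes\Q$.

Let $\omega$ be the invariant K\"ahler form in the class of $L$. It makes $\Lie A$ a Hermitian space. If $B$ is an abelian subvariety, the orthogonal projector $\pi$ with kernel $\Lie B$ belongs to $\End(A)\otimes\Q$. We call such a $\pi$ simply a \emph{projector}. A non-zero projector has operator norm $1$, so $c^{-1}\le|\pi|\le c$.

For $a\in\Z^r$ and $z\in A^r$ we write $|a|=\max|a_i|$ and $a\cdot z=\sum a_iz_i$.

\begin{lem}\label{gen}
Let $\Gamma$ have rank $r$ and depth at least a suitable constant. There is $z\in\Gamma^r$ such that
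\[
c^{-1}\delta(\Gamma)|a|^2\le\hh(a\cdot z)\le c\,\lambda(\Gamma)|a|^2\qquad\text{for all }a\in\Z^r.
\]
\end{lem}
\begin{proof}
A non-zero $P\in\Gamma$ has a non-zero affine coordinate $P_j/P_0$, and this is divisible by $\mathfrak a$. Hence $h(P)\ge\delta(\Gamma)$ and $\hh(P)\ge\delta(\Gamma)/2$. Let $z_1,\dots,z_r$ realize the successive minima of $\Gamma$. Then $\hh(z_i)\le\lambda(\Gamma)$, which gives the upper bound.

By Minkowski's second theorem, the product of the lengths of the $z_i$ is at most $c$ times the covolume of the lattice they generate. So the distance from $z_i$ to the span of the others is at least $c^{-1}$ times its length. This gives the lower bound.
\end{proof}

\section{Estimates for morphisms and projections}

In this section we represent group morphisms by forms, and subvarieties by power series, with bounds at every place.

\subsection{Group morphisms}

\begin{lem}\label{forms}
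There is an integer constant $c_0$ with the following property. Let $\alpha\ge b\ge1$ be integers, let $a\in\Z^r$ with $|a|\le\alpha$, and let $\beta\in\End(A)$ with $|\beta|\le b$. Put
\[
\psi:A^r\times A\to A,\qquad\psi(z,x)=a\cdot z-\beta x.
\]
There are at most $c$ tuples $\Psi=(\Psi_0,\dots,\Psi_n)$ of forms of bidegree $(D_1,D_2)=(c_0\alpha^2,c_0b^2)$, and a family $\gamma$ of size at most $c\alpha^2$, such that:
\begin{enumerate}
\item each $\Psi(z,x)$ is zero or a coordinate vector of $\psi(z,x)$;
\item $\|\Psi_i\|_v\le\gamma_v$ for all $\Psi$, $i$ and $v$;
\item for each $(z,x)$ and $v$, some $\Psi$ satisfies $|\Psi(z,x)|_v\ge\gamma_v^{-1}|z|_v^{D_1}|x|_v^{D_2}$.
\end{enumerate}
\end{lem}
\begin{proof}
By the theorem of the cube and projective normality, there are forms $S_{ij}(P,Q)$ of bidegree $(2,2)$ which give the Segre coordinates of $(P+Q,P-Q)$ everywhere on $A^2$. By the effective Nullstellensatz there is a family $\kappa$ of size at most $c$ such that
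\[
\|S_{ij}\|_v\le\kappa_v,\qquad\max_{i,j}|S_{ij}(P,Q)|_v\ge\kappa_v^{-1}|P|_v^2|Q|_v^2.
\]
For fixed $j$, the vector $(S_{ij}(P,Q))_i$ is zero or represents $P+Q$. It attains the above maximum if the $j$-th coordinate of $P-Q$ is a largest one at $v$. The same holds with sum and difference exchanged.

Fix $j$. Define tuples of forms by $\varphi_1(P)=P$ and
\[
\varphi_{2m}=\big(S_{i0}(\varphi_m,\varphi_m)\big)_i,\qquad\varphi_{2m+1}=\big(S_{ij}(\varphi_{m+1},\varphi_m)\big)_i\qquad(m\ge1).
\]
Then $\varphi_m(P)$ is zero or represents $mP$. The degrees satisfy $f(2m)=4f(m)$ and $f(2m+1)=2f(m)+2f(m+1)$, so $f(m)\le2m^2-1$. By induction the components of $\varphi_m$ have norm at most $\kappa_v^{f(m)-1}$, and
\[
|\varphi_m(P)|_v\ge\kappa_v^{1-f(m)}|P|_v^{f(m)}\qquad\text{whenever }|P_j|_v=|P|_v.
\]

Each $e_j$ is represented by finitely many fixed tuples of forms without common zero, with similar upper and lower bounds. We compose these tuples with the $\varphi_m$, and then add or subtract the $r+\varrho$ terms of $\psi$ using the $S_{ij}$. This involves a bounded number of choices. Finally we multiply by powers of coordinates, in a bounded number of ways, to reach degree $D_1$ in each $z_i$ and $D_2$ in $x$. The resulting forms can be written in the Segre coordinates of $z$ without increasing their norms.
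\end{proof}

\subsection{Linear projections}

\begin{lem}\label{proj}
Let $V\subset\PP^l$ have dimension $u$ and degree at most $\Delta$, where $\Delta\ge2$, and let $p\in V$. There is a basis $W_0,\dots,W_l$ of linear forms, with integer coefficients of absolute value at most $\Delta^c$, such that:
\begin{enumerate}
\item $W_0(p)\neq0$, and $W_1,\dots,W_l$ vanish at $o=(1,0,\dots,0)$;
\item $W_0,\dots,W_u$ have no common zero on $V$;
\item for each $j>u$ there is an irreducible form $P_j(W_0,\dots,W_u,W_j)$, monic in $W_j$ and vanishing on $V$, with $\deg P_j\le\Delta$ and $h(P_j)\le\Delta^c(h_2(V)+1)$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $f_V$ be the Chow form. The product $f_V(W_0,\dots,W_u)W_0(p)W_0(o)$ has degree at most $\Delta+2$ in each coefficient of the $W_j$. So it is non-zero for some integer coefficients of absolute value at most $\Delta+2$. Complete these forms to a basis by coordinate forms. For $j\ge1$ replace $W_j$ by $W_0(o)W_j-W_j(o)W_0$. This gives (1) and (2).

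The image of $V$ under $(W_0:\dots:W_u:W_j)$ is a hypersurface of degree at most $\Delta$ which avoids $(0:\dots:0:1)$. Let $P_j$ be its equation. A power of its Chow form is obtained from $f_V$ by a linear substitution with integer coefficients at most $\Delta^c$. Gelfond's inequality now bounds $h(P_j)$.
\end{proof}

\subsection{Local parameters}
Keep the notation of Lemma~\ref{proj}, and assume that no $\partial P_j/\partial W_j$ vanishes at $p$. The equations $P_j=0$ then define a scheme which is smooth of dimension $u$ at $p$, and so equals $V$ near $p$. Put $p_j=W_j(p)/W_0(p)$. Define power series in $\tau=(\tau_1,\dots,\tau_u)$ by $w_0=1$ and $w_j=p_j+\tau_j$ for $1\le j\le u$. For $j>u$ let $w_j$ be the root of $P_j(w_0,\dots,w_u,\cdot)$ with constant term $p_j$. The substitution $W_j/W_0\mapsto w_j$ embeds the local ring of $V$ at $p$ in $K[[\tau]]$.

\begin{lem}\label{param}
There is a family $\gamma$ of size at most $\Delta^c(h_2(V)+h(p)+1)$ such that
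\[
\|w_j-p_j\|_{v,\,\theta/\gamma_v}\le\theta\qquad\text{for all }j,\ v\text{ and }0<\theta\le1.
\]
\end{lem}
\begin{proof}
Fix $j>u$ and put $Q(\tau,s)=P_j(1,p_1+\tau_1,\dots,p_u+\tau_u,p_j+s)$. Let $q\ne0$ be the coefficient of $s$ in $Q$, and let $\kappa_v=\|Q\|_v/|q|_v\ge1$. By the product formula $\kappa$ has size $h(Q)\le\Delta^c(h_2(V)+h(p)+1)$.

The series $w_j-p_j$ is the $\tau$-adic limit of the iterates of $0$ under
\[
s\longmapsto-\big(Q(\tau,s)-qs\big)/q.
\]
Each monomial of $Q-qs$ is divisible by $s^2$ or by some $\tau_i$. Take the radius $\rho=\theta/\kappa_v^2$. If $\|s\|_{v,\rho}\le\theta/\kappa_v$, each such monomial has norm at most $\rho$, so the image of $s$ has norm at most $\kappa_v\rho=\theta/\kappa_v$. The limit satisfies the same bound. We take for $\gamma_v$ the product over $j$ of the numbers $\kappa_v^2$.
\end{proof}

\section{Estimates for intersection numbers}\label{sec:int}

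In this section and the next we fix $X\subset A$, a point $x\in X$ and $\beta=m\pi\in\End(A)$, where $m\ge1$ is an integer and $\pi$ is a projector. We assume that one of the following holds:
\begin{enumerate}
\item[(i)] $x\in X^\circ$ and $\pi=1$;
\item[(ii)] $X$ is a transverse curve and $\pi$ has rank at least $2$.
\end{enumerate}
We put $b=|\beta|$, so that $c^{-1}m\le b\le cm$. We also fix $z\in A^r$ and real numbers $\Delta\ge2$ and $\delta\ge\mu\ge1$ such that
\begin{equation}\label{hz}
\Delta^{-1}\delta|a'|^2\le\hh(a'\cdot z)\le\Delta\delta|a'|^2\qquad\text{for all }a'\in\Z^r.
\end{equation}

\subsection{A bound for the second factor}
Let $Z\subset X$ be a subvariety through $x$, of dimension $u'\ge1$ and degree at most $\Delta$. Pull back $\omega^{u'+1}$ to $A\times Z$ by $(y,x')\mapsto y-\beta x'$ and integrate along $Z$. We obtain an invariant $(1,1)$-form $\eta$ on $A$. As a Hermitian form it is
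\begin{equation}\label{eta}
\eta(\zeta)=(u'+1)\int_Z|\zeta\wedge\beta\zeta_1\wedge\dots\wedge\beta\zeta_{u'}|^2\,\omega^{u'},
\end{equation}
where $\zeta_1,\dots,\zeta_{u'}$ is an orthonormal basis of the tangent space at the variable point of $Z$.

\begin{lem}\label{second}
We have $\eta\ge\Delta^{-c}b^{2u'}\omega$.
\end{lem}
\begin{proof}
In case (i) we have $\eta=m^{2u'}\eta_1$, where $\eta_1$ is the form obtained for $\beta=1$. Its cohomology class is integral, and its eigenvalues with respect to $\omega$ lie between $0$ and $(u'+1)\Delta$. Suppose that $\eta_1(\zeta)=0$ with $\zeta\ne0$. Then $\zeta$ is tangent to $Z$ at all smooth points, so $Z$ has a stabilizer of positive dimension. This contradicts $x\in X^\circ$. Hence $\int_A\eta_1^g$ is a positive integer, and the product of the eigenvalues is at least $1/\deg A$. Each of them is therefore at least $\Delta^{-c}$.

In case (ii) we have $Z=X$. The Hermitian operator $S=\int_X\zeta_1\zeta_1^*\,\omega$ has trace $\deg X$. The sum map $X^g\to A$ is surjective, so the integral of the pull-back of $\omega^g$ is a positive integer. By the Cauchy--Binet formula this integral is $(g!)^2\det S$. Thus $S\ge\Delta^{-c}$, and $S'=\beta S\beta^*$ satisfies $S'\ge\Delta^{-c}m^2\pi$. Now \eqref{eta} reads
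\[
\eta(\zeta)=2\big(|\zeta|^2\tr S'-\langle S'\zeta,\zeta\rangle\big).
\]
This is at least $2|\zeta|^2$ times the second largest eigenvalue of $S'$. Since $\pi$ has rank at least $2$, that eigenvalue is at least $\Delta^{-c}m^2$.
\end{proof}

\subsection{A bound for the product}
Let $L_1$ and $L_2$ be the hyperplane classes on the two factors of $A^r\times A$.

\begin{propo}\label{inter}
Let $Z$ be as above. Let $Y\subset A^r$ be a subvariety through $z$ of dimension $u\ge1$, with $\deg Y\le\Delta$ and $h_2(Y)\le\Delta\mu$. There is a constant $c$ such that, if $\delta\ge\Delta^c\mu$, then for every $a\in\Z^r$ the map $\psi(z',x')=a\cdot z'-\beta x'$ satisfies
\[
(\psi^*L)^{u'+1}\cdot L_1^{u-1}\cdot(Y\times Z)\ \ge\ \Delta^{-c}|a|^2b^{2u'}.
\]
\end{propo}
\begin{proof}
View $a$ as a morphism $A^r\to A$ and put $Q_Y(a)=a^*L\cdot L_1^{u-1}\cdot Y$. Integrating first along $Z$, Lemma~\ref{second} shows that the intersection number is at least $\Delta^{-c}b^{2u'}Q_Y(a)$.

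The quadratic form $Q_Y$ is semi-positive and integer valued, and it is at most $\Delta$ on each standard basis vector. Suppose that it is degenerate. By Cramer's rule it vanishes at some $a'\in\Z^r$ with $0<|a'|\le\Delta^c$. Then the morphism $a'$ is constant on $Y$. Choosing $y\in Y$ as in \eqref{zhang}, we obtain
\[
\Delta^{-1}\delta\le\hh(a'\cdot z)=\hh(a'\cdot y)\le\Delta^c\mu,
\]
which the hypothesis excludes. So the integer matrix of $2Q_Y$ has determinant at least $1$, and $Q_Y(a)\ge\Delta^{-c}|a|^2$.
\end{proof}

The important feature is the exponent $u'+1$. The map $\psi$ has rank at least $u'+1$ on $Y\times Z$, but only rank $u'$ on $\{0\}\times Z$, which is where our auxiliary form will vanish.

\section{The auxiliary form}\label{sec:aux}

We keep the notation of Section~\ref{sec:int} and add three assumptions. First, $z$ reduces to zero modulo an ideal $\mathfrak a$ of $K$ with $\log N\mathfrak a=[K:\Q]\,\delta$. Second,
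\begin{equation}\label{rel}
a\cdot z=\beta x
\end{equation}
for some non-zero $a\in\Z^r$. Third, with $\alpha=|a|$ and $t=\alpha^2/b^2$,
\begin{equation}\label{hx}
\Delta^{-1}t\delta\le\hh(x)\le\Delta t\delta.
\end{equation}
Conditions \eqref{hz} and \eqref{hx} remain true when $\Delta$ is increased. We call a pair of varieties $(Y,Z)$ \emph{$\Delta$-admissible} if $z\in Y\subset A^r$, $x\in Z\subset X$, and
\[
\deg Y,\ \deg Z\le\Delta,\qquad h_2(Y)\le\Delta\mu,\qquad h_2(Z)\le\Delta\mu t.
\]

\begin{propo}\label{step}
There is a constant $c_1$ with the following property. Suppose that $t\ge\Delta^{c_1}$ and $\delta\ge\Delta^{c_1}\mu$. If $(Y,Z)$ is $\Delta$-admissible, then there is a $\Delta^{c_1}$-admissible pair of smaller total dimension.
\end{propo}

The proof occupies the rest of this section. We choose $c_1$ last; the constants $c$ below do not depend on it.

\subsection{Choice of coordinates}
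By \eqref{hz} and \eqref{hx} we have $h_2(\{z\})>\Delta\mu$ and $h_2(\{x\})>\Delta\mu t$. So $u=\dim Y$ and $u'=\dim Z$ are positive.

Apply Lemma~\ref{proj} to $(Y,z)$ and to $(Z,x)$. We obtain coordinates $W$ and $W'$, and forms $P_j$ and $P'_j$ with
\[
h(P_j)\le\Delta^c\mu,\qquad h(P'_j)\le\Delta^c\mu t.
\]
Since $P_j$ is irreducible, $\partial P_j/\partial W_j$ does not vanish on $Y$. If it vanishes at $z$, we cut $Y$ by it, take a component through $z$, and conclude by \eqref{bez}. The same applies to $Z$. So we may assume that Lemma~\ref{param} applies to both factors. We call the resulting power series $w(\tau)$ and $w'(\tau')$.

From now on we write $z$ and $x$ in the new coordinates, normalized by $W_0(z)=W'_0(x)=1$. Then
\begin{equation}\label{newh}
\sum_v\log|z|_v\le\Delta^c\delta,\qquad\sum_v\log|x|_v\le\Delta^ct\delta.
\end{equation}
We also write the tuples $\Psi$ of Lemma~\ref{forms} as forms in $W,W'$. That lemma then holds with a family $\gamma$ of size at most $c\alpha^2\log\Delta$.

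For finite $v$ put $\theta_v=\min(1,|\mathfrak a|_v/|W_0(o)|_v)$, and for infinite $v$ put $\theta_v=1$. The forms $W_j$ have integer coefficients, and vanish at $o$ for $j\ge1$. Hence
\begin{equation}\label{theta}
|W_j(z)|_v\le\theta_v\quad\text{if }j\ge1\text{ and }\theta_v<1,\qquad-\delta\le\sum_v\log\theta_v\le-\frac\delta2.
\end{equation}
For the last inequality we used $\log|W_0(o)|\le c\log\Delta\le\delta/2$.

\subsection{Construction}
Let $M_1,M_2$ be positive integers to be chosen, and let $s$ be an integer which is large in terms of all the other data, including $K$. Put
\[
k_1=s\alpha^2,\qquad k_2=sb^2,\qquad T=M_1k_1,\qquad\ell=M_2s,
\]
and $d_i=\ell D_i+k_i=(c_0M_2+1)k_i$. Thus $d_1=td_2$. Until $M_1$ and $M_2$ are chosen, the constants do not depend on them.

Let $G(U,W,W')$ be a form of tridegree $(\ell,k_1,k_2)$, where $U=(U_0,\dots,U_n)$. For each $\Psi$, let $R_\Psi$ be the remainder of $G(\Psi,W,W')$ on division by all the monic forms $P_j$ and $P'_j$. It has bidegree $(d_1,d_2)$ and depends linearly on $G$. The remainder of $W_j^e$ modulo $P_j$ has norm at most $\|P_j\|_v^e$. Therefore
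\begin{equation}\label{normR}
\|R_\Psi\|_v\le\|G\|_v\,\gamma'_v,\qquad\gamma'_v=\gamma_v^\ell\prod_j\|P_j\|_v^{d_1}\prod_j\|P'_j\|_v^{d_2},
\end{equation}
and the family $\gamma'$ has size at most $\Delta^c\mu d_1$.

We require that
\begin{equation}\label{vanish}
\text{every monomial of every $R_\Psi$ has degree at least $T$ in $W_1,\dots,W_u$.}
\end{equation}
In $R_\Psi$ the variables $W_j$ with $j>u$, and $W'_j$ with $j>u'$, have exponents less than $\Delta$. So the number of linear conditions in \eqref{vanish} is at most
\begin{equation}\label{eqs}
\Delta^cT^u(d_2+1)^{u'}\le\Delta^cM_1^uM_2^{u'}k_1^uk_2^{u'}.
\end{equation}

We take $G$ in the span of a maximal set of monomials which are linearly independent on the graph of $\psi$ over $Y\times Z$. As $s\to\infty$, their number is asymptotic to
\[
(\ell\psi^*L+k_1L_1+k_2L_2)^{u+u'}\cdot(Y\times Z)\big/(u+u')!.
\]
The three classes are nef, so we may keep only the term of Proposition~\ref{inter}. The number of unknowns is thus at least
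\begin{equation}\label{unk}
\Delta^{-c}\ell^{u'+1}k_1^{u-1}\alpha^2b^{2u'}=\Delta^{-c}M_2^{u'+1}k_1^uk_2^{u'}.
\end{equation}

Compare \eqref{eqs} and \eqref{unk}. There is a constant $c_2$ such that, whatever the value of $M_1$, the choice
\begin{equation}\label{M2}
M_2=\lceil\Delta^{c_2}\rceil M_1^u
\end{equation}
gives at least twice as many unknowns as equations. By \eqref{normR} and Siegel's Lemma, there is a form $G$ satisfying \eqref{vanish}, not identically zero on the graph, with
\begin{equation}\label{hG}
h(G)\le\Delta^c\mu d_1.
\end{equation}
The terms $O(\log s)$ and $O_K(1)$ have been absorbed because $s$ is large.

\subsection{A bound for the index}
By \eqref{rel} we have $\psi(z,x)=0$, so each $\Psi(z,x)$ has the form $(\Psi_0(z,x),0,\dots,0)$. For any $\Psi$ with $\Psi_0(z,x)\ne0$, put
\[
f=G\Big(\frac{\Psi(w,w')}{\Psi_0(w,w')},\,w,\,w'\Big)\in K[[\tau,\tau']].
\]
This series is non-zero and independent of $\Psi$, and
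\begin{equation}\label{Rf}
R_\Psi(w,w')=\Psi_0(w,w')^\ell f.
\end{equation}
Let $\xi\,\tau^i\tau'^{\,i'}$ be a non-zero term of $f$ for which $\sigma=|i|/d_1+|i'|/d_2$ is minimal. By minimality, the coefficient of the same monomial in \eqref{Rf} is $\Psi_0(z,x)^\ell\xi$.

Fix a place $v$. Apply Lemma~\ref{param} with $\theta=\theta_v$ on $Y$ and with $\theta=1$ on $Z$. It gives radii $\rho_v$ for $\tau$ and $\rho'_v$ for $\tau'$ such that
\begin{equation}\label{radii}
-\sum_v\log\rho_v\le\Delta^c\delta,\qquad-\sum_v\log\rho'_v\le\Delta^ct\delta.
\end{equation}
Write $2_v$ for $2$ if $v$ is infinite and for $1$ otherwise. At these radii $\|w_j\|\le2_v|z|_v$ and $\|w'_j\|\le2_v|x|_v$. If $\theta_v<1$, then \eqref{theta} gives $\|w_j\|\le\theta_v$ for all $j\ge1$. So \eqref{vanish} implies, at every place,
\[
\|R_\Psi(w,w')\|\le\|R_\Psi\|_v\,2_v^{d_1+d_2}\,\theta_v^T\,|z|_v^{d_1}|x|_v^{d_2}.
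\]
Now choose $\Psi$, depending on $v$, as in Lemma~\ref{forms}(3), and divide by $|\Psi_0(z,x)|_v^\ell$. We obtain
\[
|\xi|_v\le\|G\|_v\,\gamma'_v\,\gamma_v^\ell\,2_v^{d_1+d_2}\,\theta_v^T\,|z|_v^{k_1}|x|_v^{k_2}\,\rho_v^{-|i|}(\rho'_v)^{-|i'|}.
\]
We apply the product formula to $\xi$. Using \eqref{newh}, \eqref{theta}, \eqref{hG}, \eqref{radii} and $k_1=tk_2$, we find
\[
\tfrac12M_1k_1\delta\le\Delta^{c_3}\Big(M_2k_1\mu+k_1\delta+(|i|+t|i'|)\,\delta\Big),
\]
where the constant $c_3$ does not depend on $M_1$.

Take $M_1=\lceil6\Delta^{c_3}\rceil$. Then $M_2\le\Delta^c$ by \eqref{M2}, so $M_2\mu\le\delta$ when $c_1$ is large. The inequality becomes $3k_1\le2k_1+|i|+t|i'|$. Hence
\begin{equation}\label{index}
\sigma=\frac{|i|+t|i'|}{d_1}\ge\frac{k_1}{d_1}\ge\Delta^{-c}.
\end{equation}

\subsection{Lowering the dimension}
Fix $\Psi$ with $\Psi_0(z,x)\ne0$ and put $R=R_\Psi$. The ring $K[W,W']/(P_j,P'_j)$ is a free bigraded module, of rank at most $\Delta^c$, over $K[W_0,\dots,W_u,W'_0,\dots,W'_{u'}]$. Write the characteristic polynomial of multiplication by $R$ as
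\[
y^e(y^\nu+\Phi_1y^{\nu-1}+\dots+\Phi_\nu),\qquad\Phi=\Phi_\nu\ne0.
\]
Here $\nu\ge1$, since $R$ has non-zero image in the domain $K[[\tau,\tau']]$ and so is not nilpotent. The form $\Phi$ has bidegree $(\nu d_1,\nu d_2)$. Up to sign it is a sum of principal minors of the multiplication matrix, so \eqref{normR} and \eqref{hG} give $h(\Phi)\le\Delta^c\mu d_1$.

By the Cayley--Hamilton theorem, $R(w,w')$ divides $\Phi(w,w')$ in $K[[\tau,\tau']]$. By \eqref{Rf} and \eqref{index}, the index of $\Phi$ at the image of $(z,x)$ in $\PP^u\times\PP^{u'}$ is at least $\sigma/\nu\ge\Delta^{-c}$.

As $t\ge\Delta^{c_1}$, Theorem~\ref{product} applies. The image of $(z,x)$ lies in a proper product $V_1\times V_2$ with
\[
\deg V_1,\ \deg V_2\le\Delta^c,\qquad h_2(V_1)\le\Delta^c\mu,\qquad h_2(V_2)\le\Delta^c\mu t.
\]
Suppose that $V_1\neq\PP^u$. Lemma~\ref{proj}(3) gives a non-zero form in $W_0,\dots,W_u$ which vanishes on $V_1$, of degree at most $\Delta^c$ and height at most $\Delta^c\mu$. This form vanishes at $z$. It does not vanish on $Y$, because $Y$ projects onto $\PP^u$. We cut $Y$ by it and take a component through $z$. By \eqref{bez} the new pair is $\Delta^c$-admissible. If $V_2\neq\PP^{u'}$ we cut $Z$ in the same way. This proves Proposition~\ref{step}.\qed

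\section{The proof of the main theorem}

We first show that a projector does not lose much height on a transverse curve. We then prove Theorem~\ref{main} and its corollaries.

\subsection{Transverse curves}
The next lemma is a form of the Manin--Dem'janenko theorem. Its proof follows the approach of \cite{CVV,Via}.

\begin{lem}\label{MD}
Let $X$ be a transverse curve and $\pi$ a non-zero projector. Then every $x\in X$ satisfies
\[
\hh(x)\le(2\deg X)^c\big(\hh(\pi x)+h_2(X)+1\big).
\]
\end{lem}
\begin{proof}
Let $Q$ be an integer larger than a suitable constant. By Dirichlet's theorem there are an integer $q$ with $1\le q\le Q^\varrho$, and $\beta_0\in\End(A)$, such that $|\beta_0-q\pi|\le1/Q$. Then $\beta_0\ne0$, so $\beta_0$ is not constant on $X$. Moreover
\[
\hh(\beta_0x)\le2q^2\hh(\pi x)+cQ^{-2}\hh(x).
\]

By Lemma~\ref{forms}, with $a=0$ and $z=0$, the map $\beta_0$ is represented near $x$ by a tuple $\Psi$ of forms of degree and height at most $cq^2$. Let $y$ be a coordinate vector of $\beta_0x$. All the forms $y_j\Psi_i-y_i\Psi_j$ vanish at $x$, and one of them does not vanish on $X$. By \eqref{bez},
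\[
\hh(x)\le cq^2h_2(X)+c\deg X\,\big(\hh(\beta_0x)+q^2\big).
\]
Take $Q$ to be a large constant multiple of $\deg X$. The term in $\hh(x)$ on the right is then at most $\hh(x)/2$, and the lemma follows.
\end{proof}

\subsection{The proof of Theorem \ref{main}}
In case (i) put $\pi=1$. In case (ii) let $\pi$ be the projector with kernel $\Lie B$, and replace $\Gamma$ by $\sum_je_j\Gamma$. This multiplies the rank by at most $\varrho$, and $\lambda(\Gamma)$ by at most a constant. The depth is unchanged, because endomorphisms extend to the abelian scheme. We still call the rank $r$, and we write $\delta=\delta(\Gamma)$.

In both cases $\pi x\in\Gamma\otimes\Q$, and
\begin{equation}\label{back}
\hh(x)\le\Lambda^c\big(\hh(\pi x)+h_2(X)+1\big).
\end{equation}
This is trivial in case (i), and it is Lemma~\ref{MD} in case (ii). So we may assume that $\pi x\neq0$.

Let $C$ be a large constant, and assume that $\delta\ge\Lambda^C$. Take $z$ as in Lemma~\ref{gen}. For some integer $m\ge1$ we have $\beta=m\pi\in\End(A)$ and $\beta x=a\cdot z$, with $a\in\Z^r$ non-zero. Put $t=|a|^2/|\beta|^2$. Lemma~\ref{gen} gives
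\begin{equation}\label{hpi}
c^{-1}t\delta\le\hh(\pi x)\le c\Lambda t\delta.
\end{equation}
If $t\le\Lambda^C(1+h_2(X)/\delta)$, the theorem follows from \eqref{back} and \eqref{hpi}.

Suppose the contrary, and put $\mu=1+h_2(X)/t$. Then
\[
t\ge\Lambda^C,\qquad h_2(X)\le t\delta,\qquad\delta\ge\tfrac12\Lambda^C\mu.
\]
By Lemma~\ref{gen}, \eqref{back} and \eqref{hpi}, conditions \eqref{hz} and \eqref{hx} hold with $\Delta=\Delta_0=\Lambda^c$, where $c$ does not depend on $C$. After increasing this $c$, the pair $(A^r,X)$ is $\Delta_0$-admissible.

Put $\Delta_{j+1}=\Delta_j^{c_1}$ and $j_0=(r+1)g+1$. Choose $C$ so that $\frac12\Lambda^C\ge\Delta_{j_0}$. Then Proposition~\ref{step} can be applied $j_0$ times in succession. This is impossible, since $A^r\times X$ has dimension less than $j_0$.\qed

\subsection{The proof of Corollary \ref{twist}}
Let $p\notin\Sigma$ divide $d$. Conjugation acts trivially modulo the prime of $\Q(\sqrt d)$ above $p$. So every $P\in A_d(\Q)$ is congruent to $-P$ there, and $2P$ reduces to zero. Hence every subgroup $\Gamma\subset2A_d(\Q)$ of positive rank satisfies
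\[
\delta(\Gamma)\ge\tfrac12\log|d|-c.
\]
If also $\lambda(\Gamma)\le4H$ and $|d|$ is large, then $\delta(\Gamma)\le cH$ and
\[
\Lambda\le\frac{cH\deg\Ci}{\log|d|}\le c(\log|d|)^{2\varepsilon}.
\]
For $\varepsilon$ small and $|d|$ large, Theorem~\ref{main} applies to $\Gamma$ and gives the stated bound.

In case (a) take $\Gamma=2A_d(\Q)$ and use part (i); if the rank is $0$ there is nothing to prove. In case (b) let $\Gamma_0$ be generated by the $\rho$ given points, and take $\Gamma=(2\Gamma_0)^N$. The coordinates of $x$ span a space of dimension at most $N-2$ in $(E_d(\Q)/\Gamma_0)\otimes\Q$. So some integer matrix $\varphi:E^N\to E^2$ of rank $2$ sends $x$ into $\Gamma_0^2$. Then $x\in\Gdiv+B$, where $B$ is the identity component of $\ker\varphi$, and part (ii) applies.\qed

\subsection{The proof of Corollary \ref{disc}}
Here the constants also depend on $\Ci$, $k$ and $e$. Let $K'$ be the Galois closure of $K/k$. For each prime of $k$ which ramifies in $K$, choose a prime $\mathfrak P$ of $K'$ above it, and an element of the inertia group of $\mathfrak P$ which moves $x$. The exponents in the discriminant of $K/k$ are bounded, and so is $[K':k]$. Hence a single element $\iota$ is chosen for a set of primes with $\sum\log N\mathfrak P\ge c^{-1}\log|D_K|$.

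The group $\Gamma=(1-\iota)J(K)$ reduces to zero at these primes, outside $\Sigma$, and it has rank at most $r$. Let $y\in J$ be the class of $x-\iota x$. It lies in $\Gdiv$, as one sees by applying $1-\iota$ to the class of $(2g-2)x$ minus a canonical divisor. It also lies on the surface $X=\Ci-\Ci$. Since $J$ is simple and $g\ge3$, we have $X^\circ=X$.

If $\Gamma$ has rank $0$, then $\hh(y)=0$. Otherwise $\lambda(\Gamma)\le4H$ and $\delta(\Gamma)\ge c^{-1}\log|D_K|$. As in the previous proof, Theorem~\ref{main}(i) gives the stated bound for $\hh(y)$. Finally $x\ne\iota x$, so Mumford's inequality \cite{Mum}, whose constants are effective, gives $\hh(x)\le c(\hh(y)+1)$.\qed

\subsection{The proof of Corollary \ref{fermat}}
Let $E$ be the curve $V^2=U^3-U$ and let $F$ be the quartic $X^4+Y^4=1$. Define
\[
\varphi:F\to E^2,\qquad\varphi(X,Y)=\big((-X^2,XY^2),\,(-Y^2,X^2Y)\big).
\]
This map is birational onto its image $\Ci$. The two pull-backs of $dU/V$ have the non-constant ratio $-Y/X$, so $\Ci$ is transverse.

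The map $(u,v)\mapsto(u/p^{1/2},v/p^{3/4})$ identifies the rational points of $v^2=u^3-pu$ with a group $\Gamma_p\subset E(\Q(p^{1/4}))$. Descent by the $2$-isogeny shows that its rank is at most $2$: the two descent maps take values in the square classes $\{\pm1,\pm p\}$ and $\{1,2,p,2p\}$ \cite[Chapter III]{ST}. The automorphism $p^{1/4}\mapsto-p^{1/4}$ acts as $-1$ on $\Gamma_p$, and trivially modulo $p^{1/4}$. So $2\Gamma_p$ reduces to zero modulo $p^{1/4}$. For large $p$, each of its non-zero points therefore has height at least $c^{-1}\log p$.

A rational solution $(x,y)$ gives the point $P=p^{-1/4}(x,y)\in F$, with $\varphi(P)\in\Gamma_p^2$ and $h(P)\ge\frac14\log p$. Let $P_0$ be the point given by $(a,b)$; its height is exactly $\frac14\log p$. By Lemma~\ref{MD}, the two coordinates of $\varphi(P_0)$ are independent for large $p$. Thus $\Gamma=(2\Gamma_p)^2$ has rank $4$, with $\lambda(\Gamma)\le c\log p$ and $\delta(\Gamma)\ge\frac14\log p$. Theorem~\ref{main}(i) gives $\hh(\varphi(P))\le c\log p$ for every solution.

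Both successive minima of $\hh$ on $\Gamma_p$ are comparable with $\log p$. So the coordinates of $\varphi(P_0)$ generate a subgroup of bounded index, and
\begin{equation}\label{corr}
m\,\varphi(P)=\Theta\,\varphi(P_0)
\end{equation}
for an integer $m\ge1$ and a non-zero $2\times2$ integer matrix $\Theta$, both bounded by a constant. For each of these finitely many pairs $(m,\Theta)$, equation \eqref{corr} defines a closed subset of $F\times F$ of dimension at most $1$. Its isolated points can be computed, and they account only for $p\le p_0$.

Suppose then that $(P,P_0)$ lies on a curve in this subset. By transversality both sides of \eqref{corr} are finite maps on $F$. Hence $m\Ci=\Theta\Ci$, and $\Theta$ is an isogeny.

No non-zero translation preserves $\Ci$. Indeed, such a translation would yield an automorphism of $F$ of prime order without fixed points. By the Hurwitz formula $F$ would be an \'etale double cover of a curve of genus $2$, hence hyperelliptic, which a smooth plane quartic is not. Therefore $m\varphi$ and $\Theta\varphi$ are birational onto the same curve, and $P$ is the image of $P_0$ under an automorphism of $F$.

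The automorphisms of $F$ permute the homogeneous coordinates and multiply them by roots of unity. So $(|x|:|y|:p^{1/4})$ is a permutation of $(|a|:|b|:p^{1/4})$. Since $x/y$ is rational and $p^{1/4}$ is not, the permutation fixes the last coordinate. Thus $\{|x|,|y|\}=\{|a|,|b|\}$.\qed

\end{document}
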